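\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Small eigenvalues of ample hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent Let $Z$ be a smooth ample hypersurface in a complex projective manifold $X$ of dimension $n\geq 2$, equipped with the induced K\"ahler metric. By the Lefschetz theorem $Z$ is connected, so its first Laplace eigenvalue is positive. We determine how small this eigenvalue can be. For a hypersurface of degree $m$ in $\mathbb{P}^n$ at relative distance $1/K$ from the discriminant, it is at least $c_n/(1+m^{-1}\log K)$, and this is optimal in $m$ and $K$ simultaneously. More generally, the bottom of the spectrum of $Z$ is that of $X$ multiplied by $(n-1)/n$, up to an error that involves the condition number only through its logarithm.

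As applications we treat complete intersections and towers of covers, and we bound the diameter of a well-conditioned hypersurface by the logarithm of its degree.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $n,m\geq 2$, let $F\in\mathbb{C}[x_0,\dots,x_n]$ be a form of degree $m$, and let $Z\subset\mathbb{P}^n$ be its zero locus. We measure forms in the Bombieri norm, for which the monomials are orthogonal and $\|x_0^{i_0}\cdots x_n^{i_n}\|^2=i_0!\cdots i_n!/m!$. Denote by $\Sigma$ the cone of singular forms. We assume that $F\notin\Sigma$ and call
\[ \cond(F)=\frac{\|F\|}{\dist(F,\Sigma)} \]
the \emph{condition number} of $F$. The Fubini--Study metric turns $Z$ into a compact Riemannian manifold, whose Laplace eigenvalues we list as $0=\lambda_0(Z)\leq\lambda_1(Z)\leq\cdots$. We refer to $\lambda_1(Z)$ as the \emph{spectral gap}.\\

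\noindent \emph{Remark.} All submanifolds in this paper carry the induced metric. In particular, for $n=2$ we are not dealing with the hyperbolic metric of the curve $Z$.\\

Since $Z$ is connected, its spectral gap is positive. The gap tends to zero when $F$ approaches a product of two coprime forms, and one might also expect it to shrink when $m$ grows, because the volume of $Z$ is proportional to $m$. The problem we address is to find the true lower bound in terms of $m$ and $\cond(F)$.

So far the two parameters have been studied separately. For a fixed family of varieties, Gromov \cite{Gromov} bounded the gap from below by a power of the distance to the singular members. Dai and Yoshikawa \cite{DY} showed that in a one-parameter degeneration of curves with reduced central fiber, the small eigenvalues decay like the inverse of the logarithm of the parameter; see Cao \cite{Cao} for higher dimensions. The constants in these results depend on the family. For growing degree, Ancona and Gayet \cite{AG} estimated the curvature and the diameter of $Z$, and obtained a lower bound of the shape $\exp(-m^{C})$ which holds with high probability for a Gaussian form $F$.

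In Section~\ref{sec_projective} we solve the problem by proving that
\begin{equation}\label{introbound}
 \lambda_1(Z)\ \geq\ \frac{c}{1+\frac1m\log\cond(F)}
\end{equation}
for every smooth hypersurface, with $c>0$ depending on $n$ only, and that this cannot be improved except for the value of $c$. Thus the gap stays away from zero as long as the condition number is at most exponential in the degree. This covers the Fermat hypersurfaces, for instance. It also covers Gaussian forms, whose condition number is typically polynomial in $m$ \cite{BCL}, but no randomness enters the argument.

We deduce \eqref{introbound} from a Lefschetz theorem for the spectrum, which is the subject of Section~\ref{sec_main}. It applies to hypersurfaces $Z$ in an arbitrary polarized manifold $X$, and says that
\[ \lambda_k(Z)\approx\frac{n-1}{n}\,\lambda_k(X) \]
for all sufficiently small eigenvalues. The error term depends neither on the volume nor on the diameter of $X$.

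The proof is a quantitative version of the classical deduction of connectedness from the Hodge index theorem, as in \cite{Ramanujam}. In Section~\ref{sec_hodge} we use the Hodge index inequality for non-closed forms, in the spirit of Buchdahl \cite{Buchdahl} and Forn{\ae}ss--Sibony \cite{FS}, to extend slowly varying functions approximately from $Z$ to $X$. An algebraic counterpart is the theorem of Serrano \cite{Serrano}, by which maps of small degree from a sufficiently positive curve to $\mathbb{P}^1$ extend to the ambient surface. Then in Section~\ref{sec_tube} we replace $Z$ by a smooth semi-positive form supported in a thin tube. The tube has to be polynomially thin in the condition number, but only the logarithm of its width enters the final estimate.

Finally, in Section~\ref{sec_applications} we pass to complete intersections, and we show that
\begin{itemize}
\item hypersurfaces of bounded condition number in a family of covers have a uniform spectral gap if and only if the covers do,
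\item hypersurfaces of degree $m$ and at most exponential condition number have diameter $O(\log m)$,
\item the inverse gap of a smooth hypersurface over $\mathbb{Q}$ is bounded by a polynomial in its degree and its logarithmic height.
\end{itemize}

\section{Notation and conventions}\label{sec_notation}

We normalize $d^c$ so that $dd^c=\frac{i}{\pi}\partial\bar\partial$. A \emph{polarized manifold} $(X,L)$ is a connected compact complex manifold together with a Hermitian holomorphic line bundle whose curvature form $\omega$ is K\"ahler. Locally $\omega=-dd^c\log|e|$, where $e$ is a holomorphic frame of $L$. The dimension of $X$ is denoted by $n$. Functions are real-valued unless stated otherwise.

Let $Y$ be $X$ or a closed complex submanifold, and let $p=\dim Y$. We put
\[ \|u\|_Y^2=\int_Yu^2\,\omega^p,\qquad E_Y(u)=\int_Ydu\wedge d^cu\wedge\omega^{p-1}, \]
and define an operator $D_Y$ by
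\[ dd^cu\wedge\omega^{p-1}=-(D_Yu)\,\omega^p. \]
Then $E_Y(u)=\int_Y u\,D_Yu\,\omega^p$, and the non-negative Laplace--Beltrami operator is
\begin{equation}\label{normalization}
 \Delta_Y=2\pi p\,D_Y .
\end{equation}
The eigenvalues $\lambda_k(Y)$ are those of $\Delta_Y$. If the Ricci curvature of $Y$ is at least $-R$ then Bochner's formula gives
\begin{equation}\label{bochner}
 \|\nabla^2u\|_Y^2\leq\|\Delta_Yu\|_Y^2+R\,\|\nabla u\|_Y^2 .
\end{equation}

For $B\geq2$ we call $(X,L)$ \emph{$B$-bounded} if every point is the center of a holomorphic chart $\{|z|<1/B\}\subset\mathbb{C}^n$ carrying a holomorphic frame $e$ of $L$, such that
\begin{itemize}
\item at the origin the metric is the Euclidean one and $|e|=1$,
\item the partial derivatives of $\log|e|$ of order at most $10$ are bounded by $B$ in absolute value.
\end{itemize}
\medskip

\noindent \emph{Example.} Given $(X,L)$, there is a $B$ such that $(X',L^m)$ is $B$-bounded for all $m\geq1$ and all connected finite unramified covers $X'\to X$. Indeed, by compactness there are charts as above, and after multiplying $e$ by the exponential of a linear function we may assume that $\varphi=\log|e|$ vanishes to second order at the origin. These charts lift to $X'$. Passing to $L^m$ and rescaling replaces $\varphi(z)$ by $m\varphi(z/\sqrt m)$, whose derivatives are bounded independently of $m$.\\

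The \emph{condition number} of a non-zero holomorphic section $s$ of $L$ is
\[ \kappa(s)=\frac{\max_X|s|}{\min_X\left(|s|^2+|\nabla s|^2\right)^{1/2}}, \]
where $\nabla$ is the Chern connection and $|\nabla s|$ is the operator norm. It is at least $1$, because $\nabla s$ vanishes where $|s|$ is maximal. It is finite precisely when $s$ vanishes transversally. For sections of $L^m$ it is understood that $\kappa$ is computed on $(X,L^m)$, so with respect to the metric $m\omega$. Sequences of sections with bounded $\kappa$ are the uniformly transverse ones of Donaldson \cite{Donaldson}.

The letters $c,C,A$ stand for positive constants that depend on $n$ only and may change from one occurrence to the next. We reserve $A$ for exponents.

\section{The Hodge index inequality and extension of functions}\label{sec_hodge}

From now on $(X,L)$ is a polarized manifold of dimension $n\geq2$. The first lemma is the Hodge index theorem with closedness replaced by a weaker condition; compare \cite{Buchdahl,FS}.

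\begin{lemma}\label{hodge}
Let $T$ be a smooth real $(1,1)$-form on $X$ such that
\[ \int_XT\wedge\omega^{n-1}=0\qquad\text{and}\qquad dd^cT\wedge\omega^{n-2}=0. \]
Then $\int_XT^2\wedge\omega^{n-2}\leq0$.
\end{lemma}

\noindent \textsc{Proof.} By the first condition there is a smooth function $\varphi$ such that $S=T-dd^c\varphi$ satisfies $S\wedge\omega^{n-1}=0$. At each point the eigenvalues $t_1,\dots,t_n$ of $S$ with respect to $\omega$ then sum to zero, so that
\[ S^2\wedge\omega^{n-2}=\frac{\sum_{i\neq j}t_it_j}{n(n-1)}\,\omega^n=-\frac{\sum_it_i^2}{n(n-1)}\,\omega^n\leq0. \]
By Stokes' theorem and the second condition, $\int S^2\wedge\omega^{n-2}=\int T^2\wedge\omega^{n-2}$. \hfill $\blacksquare$\\

Now consider a smooth function $\psi$ and a number $\ell$ such that
\begin{equation}\label{psi}
 -\ell\leq\psi\leq0\qquad\text{and}\qquad\theta=\omega+dd^c\psi\geq0 .
\end{equation}
We view $\mu=\theta\wedge\omega^{n-1}$ as a measure and write $\|\cdot\|_\mu$ for the norm of $L^2(\mu)$. The reader should think of $\theta$ as a thickened hypersurface, with volume measure $\mu$.

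Let $w$ be a smooth function on $X$, and suppose that
\begin{equation}\label{defh}
 dd^cw\wedge\theta\wedge\omega^{n-2}=-h\,\mu
\end{equation}
for some $h\in L^2(\mu)$. The left-hand side is smooth and has integral zero. Hence there is a unique smooth function $v$ on $X$ with
\[ dd^cv\wedge\omega^{n-1}=dd^cw\wedge\theta\wedge\omega^{n-2}\qquad\text{and}\qquad\int_Xv\,\omega^n=\int_Xw\,\mu . \]
We call $v$ the \emph{extension} of $w$. It depends linearly on $w$.

\begin{lemma}\label{extension}
The extension $v$ of $w$ satisfies
\begin{enumerate}
\item[(i)] $E_X(v)\leq\|v\|_\mu\|h\|_\mu$,
\item[(ii)] $\bigl|\,\|v\|_\mu^2-\|v\|_X^2\,\bigr|\leq4\ell\,\|v\|_\mu\|h\|_\mu$,
\item[(iii)] $\|w-v\|_\mu^2\leq4\ell\,\|v\|_\mu\|h\|_\mu+\int_Xw^2\left(\theta\wedge\omega^{n-1}-\theta^2\wedge\omega^{n-2}\right)$.
\end{enumerate}
\end{lemma}

\noindent \textsc{Proof.} Integration by parts gives $E_X(v)=\int vh\,\mu$, whence (i). Next,
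\begin{align*}
 \|v\|_\mu^2-\|v\|_X^2&=\int\psi\,dd^c(v^2)\wedge\omega^{n-1}\\
 &=2\int\psi\,dv\wedge d^cv\wedge\omega^{n-1}-2\int\psi\,vh\,\mu ,
\end{align*}
and (ii) follows from $|\psi|\leq\ell$ and (i). Finally, $v$ was chosen such that Lemma~\ref{hodge} applies to $T=w\theta-v\omega$. It yields
\[ \int w^2\,\theta^2\wedge\omega^{n-2}-2\int wv\,\mu+\|v\|_X^2\leq0 . \]
Subtracting the left-hand side from $\|w-v\|_\mu^2$ and using (ii), we obtain (iii). \hfill $\blacksquare$

\section{Hypersurfaces as semi-positive forms}\label{sec_tube}

In this section $(X,L)$ is $B$-bounded and $s$ is a holomorphic section of $L$ with finite condition number $\kappa$. We scale $s$ so that $\max|s|=1$, and we write
\[ Z=\{s=0\},\qquad\sigma=\omega^{n-1}|_Z,\qquad\tau=\log|s|\leq0,\qquad Q=B\kappa\geq2 . \]
The hypersurface $Z$ is connected by the Lefschetz theorem. The Poincar\'e--Lelong formula reads
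\begin{equation}\label{PL}
 [Z]=\omega+dd^c\tau .
\end{equation}

\subsection*{The tube}
We only need crude information on the local geometry, namely that it is controlled by some power of $Q$.

\begin{lemma}\label{tube}
The set $U$ of points at distance less than $Q^{-A_0}$ from $Z$, for a suitable $A_0$ depending on $n$ only, has the following properties.
\begin{enumerate}
\item[(i)] The nearest point projection $\Pi:U\to Z$ is a smooth disc bundle, identified with a neighborhood of the zero section of the normal bundle by the exponential map. This identification distorts lengths by a factor of at most $2$, and the derivatives of $\Pi$ of order at most $3$ are bounded by $Q^A$.
\item[(ii)] Outside $U$ one has $|s|\geq Q^{-A}$, and on $U$ one has $\dist(\cdot,Z)\leq Q^A|s|$. Moreover $H=\ker\nabla s$ is a field of complex hyperplanes on $U$, whose derivative is bounded by $Q^A$.
\item[(iii)] The polarized manifold $(Z,L|_Z)$ is $Q^A$-bounded. The curvatures of $X$ and $Z$ are bounded by $Q^A$.
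\end{enumerate}
\end{lemma}

\noindent \textsc{Proof.} In one of the given charts write $s=fe$. Since $|\log|e||\leq C$ we have $|f|\leq C$. By Cauchy's estimates, on the ball of half the radius the derivatives of $f$ of order at most $11$ are bounded by $Q^A$. If the chart is centered at $z\in Z$ then $|df(0)|\geq1/\kappa$. So by the implicit function theorem, on a ball of radius $Q^{-A}$ around $z$ the set $Z$ is the graph of a single holomorphic function over $T_zZ$, with derivatives of order at most $10$ bounded by $Q^A$. This gives (iii).

It follows that the derivatives of order at most $4$ of the normal exponential map are bounded by $Q^A$ on normal vectors of length at most $Q^{-A}$. Along the zero section its differential is an isometry. The inverse function theorem gives (i) near each $z$. This suffices, because two normal geodesics of length less than $Q^{-A_0}$ that meet must start in one and the same ball of the above kind, provided that $A_0$ is large.

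Wherever $|s|\leq1/(2\kappa)$ we have $|\nabla s|\geq1/(2\kappa)$, and off $Z$ the gradient of $|s|$ has length $|\nabla s|$. So from such a point $x$, steepest descent for $|s|$ reaches $Z$ after a path of length at most $2\kappa|s(x)|$. For large $A_0$ the inequality $|s|\leq1/(2\kappa)$ holds on all of $U$, and (ii) follows. \hfill $\blacksquare$\\

In particular, for $r\leq Q^{-A}$ the set $\{|s|\leq r\}$ is a compact subset of $U$, which meets each fiber of $\Pi$ inside a disc of radius $Q^Ar$. Therefore
\begin{equation}\label{thin}
 \Pi_\ast\left(\mathbf{1}_{\{|s|\leq r\}}\,\omega^n\right)\leq Q^Ar^2\,\sigma .
\end{equation}

\begin{lemma}\label{logweight}
For $0<\delta\leq1/2$ and every Lipschitz function $g$ on $X$,
\[ \int_X|\tau|\,g^2\,\omega^n\leq C\log(Q/\delta)\,\|g\|_X^2+\delta\,\|\nabla g\|_X^2 . \]
\end{lemma}

\noindent \textsc{Proof.} For $r\leq Q^{-A}$ put $\tau_r=\max\{\log(r/|s|),0\}$, so that $|\tau|\leq\log(1/r)+\tau_r$. Cover $X$ by coordinate balls $V$ of radius $Q^{-A}$, with overlap bounded by $C$. By Lemma~\ref{tube} we have $\int_V\tau_r^n\,\omega^n\leq Q^Ar^2$. The inequalities of H\"older and Sobolev give
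\[ \int_V\tau_r\,g^2\,\omega^n\leq\|\tau_r\|_{L^n(V)}\,\|g\|^2_{L^{2n/(n-1)}(V)}\leq Q^Ar^{2/n}\int_V\left(g^2+|\nabla g|^2\right)\omega^n . \]
Now sum over the balls and take $r=\delta^{n/2}Q^{-A}$ with $A$ large. \hfill $\blacksquare$

\subsection*{The forms}
Fix a smooth non-increasing function $\chi:\mathbb{R}\to[0,1]$ that equals $1$ on $(-\infty,-1]$ and $0$ on $[0,\infty)$. For $r\leq Q^{-A}$ define
\[ \eta=\chi(\tau-\log r),\qquad\psi=\tau+\int_{\tau-\log r}^{\infty}\chi(t)\,dt . \]
Both functions are constant near $Z$, hence extend smoothly to $X$. We have $d\psi=(1-\eta)\,d\tau$ and $\log r-1\leq\psi\leq0$. For $j=1,2$ let
\[ \theta_j=\theta_j'+\theta_j'',\qquad\text{where}\quad\theta_j'=-d(\eta^j)\wedge d^c\tau,\quad\theta_j''=\eta^j\omega . \]
These forms are smooth, semi-positive and supported in $\{|s|\leq r\}$. From $dd^c\tau=-\omega$ on $X\setminus Z$ we find that $\theta_1=\omega+dd^c\psi$. So $\theta=\theta_1$ is as in \eqref{psi}, with $\ell=1+\log(1/r)$. Because $\theta_1'\wedge\theta_1'=0$ we also have
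\begin{equation}\label{square}
 \theta^2=\theta_2\wedge\omega .
\end{equation}
This identity is where the positivity of the normal bundle of $Z$ comes in.

Given a smooth function $u$ on $Z$, we let $w$ be the product of $u\circ\Pi$ with a fixed cut-off function that is supported in $U$ and equals $1$ near $\{|s|\leq r\}$.

\begin{lemma}\label{approximation}
Let $0<\delta\leq1/2$. One can choose $r$ such that $\ell\leq C\log(Q/\delta)$ and such that for all smooth functions $u$ on $Z$:
\begin{enumerate}
\item[(i)] $\bigl|\int_Xw^2\,\theta_j\wedge\omega^{n-1}-\|u\|_Z^2\bigr|\leq\delta\|u\|_Z^2$ for $j=1,2$,
\item[(ii)] equation \eqref{defh} holds with $\|h\|_\mu\leq(1+\delta)\|D_Zu\|_Z+\delta\|u\|_Z$.
\end{enumerate}
\end{lemma}

\noindent \textsc{Proof.} Write $\mu_j'=\theta_j'\wedge\omega^{n-1}$ and $\mu_j''=\theta_j''\wedge\omega^{n-1}$. Where $\theta_j'$ is non-zero its kernel is $H$, so for every form $\gamma$ of degree $2n-2$ we have
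\begin{equation}\label{restrict}
 \theta_j'\wedge\gamma=\frac{\gamma|_H}{\omega^{n-1}|_H}\;\mu_j' .
\end{equation}

We begin with (i). Off $Z$ we have $\theta_j=-d(\eta^jd^c\tau)$. The integral of $d^c\tau$ over a small loop around $Z$ tends to $1$ as the loop shrinks. So by Stokes' theorem $\theta_j$ has integral $1$ over each fiber of $\Pi$, which means that
\[ \Pi_\ast(\theta_j\wedge\Pi^\ast\sigma)=\sigma . \]
For $\gamma=\Pi^\ast\sigma$ the quotient in \eqref{restrict} equals $1$ on $Z$ and has derivative at most $Q^A$. Hence it is $1+O(Q^Ar)$ on the support of $\theta_j$. On the other hand, by \eqref{thin} the push-forwards of $\mu_j''$ and of $|\theta_j''\wedge\Pi^\ast\sigma|$ are at most $Q^Ar^2\sigma$. We conclude that
\begin{equation}\label{push}
 \Pi_\ast\mu_j'=\left(1+O(Q^Ar)\right)\sigma\qquad\text{and}\qquad0\leq\Pi_\ast\mu_j''\leq Q^Ar^2\sigma .
\end{equation}
This proves (i) with $Q^Ar$ in place of $\delta$.

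As for (ii), define functions $h'$ and $h''$ on $\{|s|\leq r\}$ by
\[ (dd^cw\wedge\omega^{n-2})|_H=-h'\,\omega^{n-1}|_H,\qquad h''=D_Xw . \]
By \eqref{restrict}, equation \eqref{defh} holds with $h\mu=h'\mu_1'+h''\mu_1''$. Thus $h$ is pointwise a convex combination of $h'$ and $h''$, and
\[ h^2\mu\leq h'^2\mu_1'+h''^2\mu_1'' . \]
Let $x$ be a point with $|s(x)|\leq r$ and put $z=\Pi(x)$. By the chain rule $h'(x)$ and $h''(x)$ are linear forms in $\nabla u(z)$ and $\nabla^2u(z)$. Their coefficients are built from $H$ and from the first two derivatives of $\Pi$ at $x$. By Lemma~\ref{tube} these coefficients, and their derivatives along the fiber over $z$, are bounded by $Q^A$. At $x=z$ we have $H=T_zZ$ and $dd^cw|_Z=dd^cu$, so that $h'(z)=D_Zu(z)$. With $J=|\nabla u|+|\nabla^2u|$ we therefore get
\[ |h'-(D_Zu)\circ\Pi|\leq Q^Ar\,(J\circ\Pi)\qquad\text{and}\qquad|h''|\leq Q^A\,(J\circ\Pi) . \]
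Together with \eqref{push} this yields
\[ \|h\|_\mu\leq(1+Q^Ar)\,\|D_Zu\|_Z+Q^Ar\,\|J\|_Z . \]
Finally $\|\nabla u\|_Z^2\leq\|u\|_Z\|\Delta_Zu\|_Z$, so by \eqref{bochner} and Lemma~\ref{tube}.(iii) we have
\[ \|J\|_Z\leq Q^A\left(\|u\|_Z+\|D_Zu\|_Z\right). \]
Both statements now follow by taking $r=\delta Q^{-A}$ with $A$ large. \hfill $\blacksquare$

\section{Small eigenvalues}\label{sec_main}

The following is our Lefschetz theorem for the spectrum.

\begin{theorem}\label{main}
Let $(X,L)$ be a $B$-bounded polarized manifold of dimension $n\geq2$. Let $Z$ be the zero locus of a holomorphic section $s$ of $L$ that vanishes transversally, and put $Q=B\kappa(s)$. Let $k\geq1$ and write $\lambda=\lambda_k(X)$. Then, with constants $c,C>0$ depending on $n$ only:
\begin{enumerate}
\item[(i)] $\lambda_k(Z)\geq c\,\min\{\lambda,\,1/\log Q\}$.
\item[(ii)] If $\lambda\leq1$ and $\varepsilon=\lambda\log(Q/\lambda)$ is at most $c$, then
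\[ \left(1-C\sqrt\varepsilon\right)\frac{n-1}{n}\,\lambda\ \leq\ \lambda_k(Z)\ \leq\ \left(1+C\varepsilon\right)\frac{n-1}{n}\,\lambda . \]
\end{enumerate}
\end{theorem}

\noindent \emph{Remark.} The threshold $1/\log Q$ has the correct order of magnitude, by the examples of Section~\ref{sec_projective}. We do not claim that the error term $\sqrt\varepsilon$ is optimal.\\

We first spell out what this means for hypersurfaces of large degree in a fixed manifold.

\begin{corollary}\label{largedegree}
Fix a polarized manifold $(X,L)$ of dimension $n\geq2$, and compute all eigenvalues with respect to $\omega$.
\begin{itemize}
\item There is a $B$ such that for all $m,k\geq1$, the zero locus $Z$ of a transversally vanishing section $s$ of $L^m$ satisfies
\[ \lambda_k(Z)\geq c\,\min\left\{\lambda_k(X),\,\frac{m}{\log(B\kappa(s))}\right\}. \]
\item Let $Z_j$ be the zero locus of a section $s_j$ of $L^{m_j}$, where $m_j\to\infty$ and $\log\kappa(s_j)=o(m_j)$. Then $\lambda_k(Z_j)\to\frac{n-1}{n}\lambda_k(X)$ for every $k$.
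\end{itemize}
\end{corollary}

\noindent \textsc{Proof.} By the example in Section~\ref{sec_notation} we can apply Theorem~\ref{main} to $(X,L^m)$, with $B$ independent of $m$. Replacing $\omega$ by $m\omega$ divides all eigenvalues by $m$. In the second statement $\varepsilon=O(m_j^{-1}\log(m_j\kappa(s_j)))$ for fixed $X$ and $k$, and this tends to zero. \hfill $\blacksquare$\\

\noindent \textsc{Proof of Theorem~\ref{main}.} We keep the notation of Section~\ref{sec_tube}. By \eqref{normalization} the $k^{\text{th}}$ eigenvalues of $D_X$ and $D_Z$ are
\[ \alpha=\frac{\lambda_k(X)}{2\pi n}\qquad\text{and}\qquad\beta=\frac{\lambda_k(Z)}{2\pi(n-1)} . \]
Both are positive. For $0<t\leq1/2$ put $e(t)=t\log(Q/t)$. This function is increasing and satisfies $e(t)\geq t$. We will find a constant $c_1>0$, depending on $n$ only, such that
\begin{align}
 \beta\leq\tfrac12,\ e(\beta)\leq c_1\quad&\Longrightarrow\quad\alpha\leq\bigl(1+C\sqrt{e(\beta)}\bigr)\,\beta ,\label{claim1}\\
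 \alpha\leq\tfrac12,\ e(\alpha)\leq c_1\quad&\Longrightarrow\quad\beta\leq\bigl(1+Ce(\alpha)\bigr)\,\alpha .\label{claim2}
\end{align}

To prove \eqref{claim1} we extend functions from $Z$ to $X$. Write $e=e(\beta)$ and apply Lemma~\ref{approximation} with $\delta=\beta^2$, so that $\ell\leq C\log(Q/\beta)$. Let $u$ be in the span of the first $k+1$ eigenfunctions of $D_Z$, the constant one included, with $\|u\|_Z=1$. Then $\|D_Zu\|_Z\leq\beta$. The associated functions $w$ and $h$ satisfy
\[ \bigl|\,\|w\|_\mu^2-1\bigr|\leq\beta^2,\qquad\|h\|_\mu\leq(1+2\beta)\beta,\qquad\ell\,\|h\|_\mu\leq Ce . \]
Let $v$ be the extension of $w$. By \eqref{square} and Lemma~\ref{approximation}.(i), the integral in Lemma~\ref{extension}.(iii) is at most $2\beta^2$. Hence
\[ \left(\|v\|_\mu-\|w\|_\mu\right)^2\leq\|w-v\|_\mu^2\leq Ce\,\|v\|_\mu+2\beta^2 , \]
which forces $\bigl|\,\|v\|_\mu-1\bigr|\leq C\sqrt e$. Now parts (ii) and (i) of Lemma~\ref{extension} give
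\[ \|v\|_X^2\geq1-C\sqrt e\qquad\text{and}\qquad E_X(v)\leq(1+C\sqrt e)\,\beta . \]
If $c_1$ is small then the linear map $u\mapsto v$ is injective. Its image is a space of dimension $k+1$ on which $E_X(v)\leq(1+C\sqrt e)\beta\,\|v\|_X^2$. The min-max principle yields \eqref{claim1}.

To prove \eqref{claim2} we restrict functions from $X$ to $Z$. Let $v$ be in the span of the first $k+1$ eigenfunctions of $D_X$, with $\|v\|_X=1$. Then
\[ \|\nabla v\|_X^2\leq C\alpha,\qquad\|D_Xv\|_X\leq\alpha,\qquad\|\nabla D_Xv\|_X\leq C,\qquad\|\nabla^2v\|_X^2\leq Q^A, \]
where the last inequality comes from \eqref{bochner}. Put $\Lambda=\log(Q/\alpha)$. Applying Lemma~\ref{logweight} with $\delta=\alpha^2Q^{-A}$ to the functions $v$, $|\nabla v|$ and $D_Xv$, we get
\[ \int|\tau|\,v^2\,\omega^n\leq C\Lambda,\qquad\int|\tau|\,|\nabla v|^2\,\omega^n\leq C\Lambda\alpha,\qquad\int|\tau|\,(D_Xv)^2\,\omega^n\leq C\Lambda\alpha^2 . \]
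By \eqref{PL} and the Cauchy--Schwarz inequality it follows that
\[ \|v\|_Z^2=1+2\int\tau\left(dv\wedge d^cv\wedge\omega^{n-1}-v\,D_Xv\,\omega^n\right)\geq1-C\Lambda\alpha . \]
Next, $dd^c(dv\wedge d^cv)=-(dd^cv)^2$. The pointwise inequality in the proof of Lemma~\ref{hodge}, applied to $S=dd^cv+(D_Xv)\,\omega$, reads $(dd^cv)^2\wedge\omega^{n-2}\leq(D_Xv)^2\,\omega^n$. Using \eqref{PL} once more, and recalling that $\tau\leq0$, we find
\[ E_Z(v)=E_X(v)+\int|\tau|\,(dd^cv)^2\wedge\omega^{n-2}\leq\alpha+C\Lambda\alpha^2 . \]
Since $\Lambda\alpha=e(\alpha)$, restriction is injective on our space if $c_1$ is small, and \eqref{claim2} follows from the min-max principle.

It remains to put things together. If the hypotheses of \eqref{claim1} hold then $\beta\geq c\alpha$. If they fail, then $\beta>1/2$, or $\beta\log Q>c_1/2$, or $\beta\log(1/\beta)>c_1/2$. In each of these cases $\beta\geq c/\log Q$, because $Q\geq2$. This proves (i). In the situation of (ii) we have $\alpha\leq1/2$ and $e(\alpha)\leq C\varepsilon$, so the upper bound is \eqref{claim2}. For the lower bound we may assume that $\beta<\alpha$. Then $e(\beta)\leq e(\alpha)$ and \eqref{claim1} applies. \hfill $\blacksquare$

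\section{Hypersurfaces in projective space}\label{sec_projective}

We return to $X=\mathbb{P}^n$ and $L=\mathcal{O}(1)$, with the Fubini--Study form $\omega=dd^c\log|x|$. In this normalization $\lambda_1(\mathbb{P}^n)=4\pi(n+1)$.

\begin{theorem}\label{projective}
Let $n,m\geq2$.
\begin{enumerate}
\item[(i)] The zero locus $Z\subset\mathbb{P}^n$ of a non-singular form $F$ of degree $m$ satisfies
\[ \lambda_1(Z)\geq\frac{c}{1+\frac1m\log\cond(F)} . \]
\item[(ii)] For every $K\geq(4n\sqrt{n+1})^m$ there is such a form with $\cond(F)\leq K$ and
\[ \lambda_1(Z)\leq\frac{C}{1+\frac1m\log K} . \]
\end{enumerate}
\end{theorem}

\noindent \emph{Remarks.}
\begin{itemize}
\item By Bourguignon, Li and Yau \cite{BLY} one always has $\lambda_1(Z)\leq\frac{n-1}{n}\lambda_1(\mathbb{P}^n)$. So (i) also has the correct order for the smaller values of the condition number that are not covered by (ii).
\item By Corollary~\ref{largedegree} and \eqref{kappacond} below, the upper bound of \cite{BLY} is attained in the limit whenever $m\to\infty$ and $\log\cond(F)=o(m)$. By (ii), one cannot replace $o(m)$ by $O(m)$ here.
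\end{itemize}
\medskip

\noindent \textsc{Proof.} We recall the standard formula for the distance to the discriminant; see \cite{Raffalli}. A form is singular at $(1:0:\dots:0)$ if and only if its coefficients at $x_0^m$ and at the monomials $x_0^{m-1}x_i$ vanish. Since the Bombieri norm is unitarily invariant, it follows that
\[ \dist(F,\Sigma)^2=\min_{|x|=1}\left(|F(x)|^2+\tfrac1m\bigl|dF(x)|_{x^\perp}\bigr|^2\right) , \]
and likewise that $|F(x)|\leq\|F\|$ for $|x|=1$. Let $s$ be the section of $\mathcal{O}(m)$ defined by $F$. With respect to $m\omega$ we have $|\nabla s|^2=\frac{\pi}{m}\bigl|dF(x)|_{x^\perp}\bigr|^2$. Therefore
\begin{equation}\label{kappacond}
 \kappa(s)\leq\cond(F),
\end{equation}
and (i) follows from Corollary~\ref{largedegree}.

For (ii), define $t\leq1/(4n)$ by $K=(\sqrt{n+1}/t)^m$, and consider
\[ F=x_0^m+x_1^m+t^m\left(x_2^m+\dots+x_n^m\right). \]
We have $\|F\|\leq\sqrt{n+1}$. For $|x|=1$, Euler's identity gives
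\[ |F(x)|^2+\tfrac1m\bigl|dF(x)|_{x^\perp}\bigr|^2\geq\frac{|dF(x)|^2}{m^2}\geq t^{2m}\sum_i|x_i|^{2m-2}\geq\frac{t^{2m}}{(n+1)^{m-1}} . \]
So $\cond(F)\leq K$. Put $T=\log(1/(4t))$. Then $T\geq c\,(1+\frac1m\log K)$, so it suffices to show that $\lambda_1(Z)\leq C/T$.

Let $\rho=(|x_0|^2+|x_1|^2)^{1/2}/|x|$ and
\[ g=\max\{1+T^{-1}\log\rho,\ 0\}. \]
This Lipschitz function takes values in $[0,1]$ and vanishes where $\rho\leq4t$. From $dd^c\log\rho\geq-\omega$ we get $dd^cg\geq-\omega/T$ as currents on $Z$, so that
\[ E_Z(g)=-\int_Zg\,dd^cg\wedge\omega^{n-2}\leq\frac mT . \]
Over the polydisc $x_1=1$, $|x_2|,\dots,|x_n|\leq1$, the hypersurface $Z$ consists of $m$ disjoint graphs on which $|x_0|\leq2$. Each of them has volume at least $c$, and on each of them $\rho^2\geq1/n$, hence $g\geq1/2$. Therefore $\|g\|_Z^2\geq cm$.

Now let $x$ be a unit vector representing a point of $Z$ with $\rho\geq4t$. Then
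\[ |x_0^m+x_1^m|\leq t^m\leq\tfrac14\max\{|x_0|,|x_1|\}^m . \]
So $x_0x_1\neq0$, and $x_0/x_1$ lies in one of the $m$ open sectors that make up $\{y\mid\operatorname{Re}y^m<0\}$. Number these sectors cyclically, let $\zeta=e^{2\pi i/m}$, and let $u$ be the complex-valued function on $Z$ that equals $\zeta^jg$ over the $j^{\text{th}}$ sector and vanishes where $g$ does. The isometry $x_0\mapsto\zeta x_0$ of $Z$ multiplies $u$ by $\zeta$, so $u$ has mean zero. As $|u|=g$ and $|\nabla u|=|\nabla g|$, its Rayleigh quotient is at most $C/T$. \hfill $\blacksquare$\\

\noindent \emph{Example.} The above estimate of the condition number is also valid for $t=1$, where it gives $\cond(F)\leq(n+1)^{m/2}$. Hence the spectral gaps of the Fermat hypersurfaces in $\mathbb{P}^n$ are bounded from below independently of the degree.

\section{Applications}\label{sec_applications}

\subsection*{Complete intersections}
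Since $B$ enters Theorem~\ref{main} only through its logarithm, the theorem can be iterated.

\begin{theorem}
Let $(X,L)$ be $B$-bounded and let $s_1,\dots,s_p$ be holomorphic sections of $L$, where $p\leq n-1$. Put $Z_0=X$, and suppose that each $s_j$ vanishes transversally on $Z_{j-1}$, with zero locus $Z_j$. Then Theorem~\ref{main} holds for $Z=Z_p$, with
\[ Q=B\prod_{j=1}^p\kappa\left(s_j|_{Z_{j-1}}\right) \]
and with $\frac{n-1}{n}$ replaced by $\frac{n-p}{n}$.
\end{theorem}

\noindent \textsc{Proof.} By Lemma~\ref{tube}.(iii) and induction, every $(Z_j,L|_{Z_j})$ is $Q^A$-bounded. Apply Theorem~\ref{main} to each inclusion $Z_j\subset Z_{j-1}$. In (ii), each step decreases the eigenvalue by a bounded factor if $c$ is small, so it changes $\varepsilon$ by a bounded factor. The ratios $\frac{n-j}{n-j+1}$ multiply to $\frac{n-p}{n}$. \hfill $\blacksquare$

\subsection*{Towers of covers}
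Fix a polarized manifold $(X,L)$ of dimension $n\geq2$ and a family of connected finite unramified covers $X_j\to X$, equipped with the pulled-back polarization.

\begin{theorem}
Let $Z_j\subset X_j$ be the zero locus of a section $s_j$ of the pull-back of $L$, and assume that $\kappa(s_j)$ is bounded. Then $\inf_j\lambda_1(Z_j)>0$ if and only if $\inf_j\lambda_1(X_j)>0$.
\end{theorem}

\noindent \emph{Remark.} When the $Z_j$ are the inverse images of one hypersurface of $X$, this follows from the Lefschetz theorem for fundamental groups and the comparison with Schreier graphs due to Brooks \cite{Brooks}. In our statement the $Z_j$ need not be covers of a common manifold.\\

\noindent \textsc{Proof.} The numbers $Q$ are bounded, by the example in Section~\ref{sec_notation}. So a gap for the $X_j$ gives a gap for the $Z_j$ by Theorem~\ref{main}.(i). If $\lambda_1(X_j)\to0$ along a subsequence, then $\lambda_1(Z_j)\to0$ along it by Theorem~\ref{main}.(ii). \hfill $\blacksquare$

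\subsection*{Diameters}
The bound of \cite{AG} for the intrinsic diameter of a hypersurface is polynomial in the degree. Away from an exponentially thin neighborhood of the discriminant it can be made logarithmic.

\begin{theorem}
Let $Z\subset\mathbb{P}^n$ be defined by a non-singular form $F$ of degree $m\geq2$. Then its intrinsic diameter is at most $C\left(1+\frac1m\log\cond(F)\right)^{1/2}\log m$.
\end{theorem}

\noindent \textsc{Proof.} Let $z\in Z$, let $V(t)$ be the volume of the intrinsic ball of radius $t$ around $z$, and let $\varrho$ be the distance to $z$ in $\mathbb{P}^n$. Since $Z$ is a minimal submanifold, there is a $t_0>0$ depending on $n$ only such that $-\Delta_Z\varrho^2\geq2(2n-2)(1-C\varrho^2)$ where $\varrho\leq t_0$. Integrating over the ball gives $tV'(t)\geq(2n-2)(1-Ct^2)V(t)$ for almost all $t\leq t_0$, whence $V(t_0)\geq c$. So this ball accounts for a fraction at least $c/m$ of the volume of $Z$.

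By Gromov and Milman \cite{GM}, if a set has at least half of the total volume, then the points at distance more than $t$ from it account for a fraction at most $\exp(-t\sqrt{\lambda_1(Z)}/3)$. Let $R$ be a median of the intrinsic distance to $z$, and apply this to the set where that distance is at least $R$. We find $R\leq t_0+C\lambda_1(Z)^{-1/2}\log m$. The closed ball of radius $R$ has at least half of the volume, and any two closed balls with that property meet. It remains to insert Theorem~\ref{projective}.(i). \hfill $\blacksquare$

\subsection*{Hypersurfaces over $\mathbb{Q}$}
For forms with integer coefficients, the condition number can be traded for the height.

\begin{theorem}
Let $Z\subset\mathbb{P}^n$ be defined by a non-singular form $F$ of degree $m\geq2$ whose coefficients are integers of absolute value at most $N$. Then
\[ \lambda_1(Z)\geq\frac{c}{m^{n-1}(m+\log N)} . \]
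\end{theorem}

\noindent \textsc{Proof.} For a form $G$ of degree $m$ let $R(G)$ be the resultant of its $n+1$ partial derivatives. Then $R$ vanishes exactly on $\Sigma$, and $R(F)$ is a non-zero integer. The resultant of $n+1$ forms of degree $m-1$ has degree $(m-1)^n$ in each of them. By Sombra \cite{Sombra}, its coefficients have absolute value at most $\binom{m+n-1}{n}^{(n+1)(m-1)^n}$.

We have $\|F\|\leq C^mN$, and the absolute values of the coefficients of any $G$ sum to at most $(n+1)^{m/2}\|G\|$. So on the ball $\|G-F\|\leq\|F\|$ we get
\[ |R(G)|\leq M=(C^mN)^{(n+1)(m-1)^n}, \]
and by the Schwarz lemma $|R(G)-R(F)|\leq2M\|G-F\|/\|F\|$ there. Take for $G$ a point of $\Sigma$ nearest to $F$; it lies in this ball because $0\in\Sigma$. We obtain $\cond(F)\leq2M$, and Theorem~\ref{projective}.(i) concludes the proof. \hfill $\blacksquare$

\end{document}
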